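\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\title{Extremal and maximal metrics for high eigenvalues on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\Neg}{\mathcal{N}}
\begin{document}
\begin{abstract}
We prove that every extremal value of the $k$-th normalized Laplace
eigenvalue on the torus is at most $8\pi k+o(1).$ The estimate applies to
all minimal tori in spheres of all dimensions, and Otsuki tori show that it
is sharp. It follows that only finitely many eigenvalues on the torus admit
a maximal metric, and that from some index on the supremum is obtained by
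attaching round spheres to one fixed minimal torus. This reduces the
Kao--Lai--Osting conjecture to finitely many indices.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Eigenvalues of tori and the statement of the main Theorem}

For a metric $g$ on the torus $\T^2,$ write
$0=\lambda_0<\lambda_1\leqslant\lambda_2\leqslant\dots$ for the spectrum of
its Laplace--Beltrami operator $\Delta$ and put
$$
\Lambda_k(\T^2,g)=\lambda_k\Area(\T^2,g),\qquad
\Lambda_k^*=\sup_g\Lambda_k(\T^2,g).
$$
A metric attaining $\Lambda_k^*$ is \emph{maximal}. A metric is
\emph{extremal} for $\Lambda_k$ if, along each analytic deformation, the two
one-sided derivatives of $\Lambda_k$ have non-positive product. It is
\emph{conformally extremal} if this holds for deformations inside its
conformal class. A minimal torus in a unit sphere carries a metric extremal
for $\Lambda_{N(2)},$ where $N(2)$ is the number of eigenvalues less than $2$
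\cite{ESI}.

We prove the following.

\begin{Theorem}\label{main}
1) There is a sequence $\varepsilon_k\to0$ such that every metric $g$ on
$\T^2$ which is extremal, or only conformally extremal, for $\Lambda_k$
satisfies
$$
\Lambda_k(\T^2,g)\leqslant8\pi k+\varepsilon_k.
$$
In particular, a minimal torus with $N(2)=k$ in a unit sphere of any
dimension has area at most $4\pi k+\varepsilon_k/2.$

2) For every odd $k\geqslant3$ there is a metric extremal for $\Lambda_k$
with $\Lambda_k(\T^2,g)>8\pi k.$

3) A maximal metric for $\Lambda_k$ exists only for finitely many $k.$

4) There are an integer $k_*\geqslant1$ and a metric $g_*,$ induced by a
possibly branched minimal immersion of $\T^2$ into a sphere, such that
$$
\Lambda_k^*=\Lambda_{k_*}(\T^2,g_*)+8\pi(k-k_*)
\qquad\text{for all }k\geqslant k_*.
$$
\end{Theorem}

The rest of the introduction describes earlier work, the results we rely on
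and the idea of the proof.

\subsection{Maximal and extremal metrics on the torus}

Nadirashvili~\cite{Nad} showed that $\Lambda_1^*=8\pi^2/\sqrt3,$ the value on
the equilateral torus. On the basis of numerical experiments, Kao, Lai and
Osting~\cite{KLO} conjectured that for higher eigenvalues it is optimal to
attach round spheres to this torus, that is,
\begin{equation}\label{conj}
\Lambda_k^*=\frac{8\pi^2}{\sqrt3}+8\pi(k-1).
\end{equation}
Pigazzini~\cite{Pig} recently proved the case $k=2.$ For general $k,$ the
closest earlier result is due to Kang~\cite{Kang}: in the conformal class of
reduced modulus $a+ib$ one has
$\Lambda_k\leqslant8\pi k+\frac{2\pi^2}{b}\lceil k/2\rceil.$ This is below the
conjectured value when $k$ is smaller than about $2b.$

Many extremal metrics are known explicitly, for example the Otsuki
tori~\cite{PenO} and the generalized Lawson tori of Penskoi~\cite{Pen}.
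Karpukhin~\cite{KarN} proved non-maximality for several such families by
estimating their areas one family at a time. As explained in~\cite{Pen}, two
things obstruct a treatment of all extremal metrics: the description of
minimal tori by spectral data~\cite{Bur,Hit} is implicit, and $N(2)$ is hard
to find.

Theorem~\ref{main} treats all extremal metrics of high index at once. They
stay below the right-hand side of~\eqref{conj} by at least
$8\pi^2/\sqrt3-8\pi-o(1).$ Conjecture~\eqref{conj} is the assertion that one
can take $k_*=1.$ We do not prove this. Our argument uses compactness and
gives no numerical bound for $k_*.$

\subsection{Extremal metrics and harmonic maps to spheres}

For a non-constant harmonic map $u:\T^2\to\mathbb S^n$ put
$$
V=|du|^2,\qquad \E(u)=\int_{\T^2}V,
$$
and let $N(u)$ be the number of negative eigenvalues of $\Delta-V.$ Both
$\E(u)$ and $N(u)$ are conformally invariant. For a minimal immersion they
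are twice the area and $N(2).$ Let $\Lambda_k[c]$ be the supremum of
$\Lambda_k$ over a conformal class $c.$ We use three known theorems.

\begin{Theorem}[El Soufi, Ilias, \cite{ESI}]\label{thESI}
If $g$ is conformally extremal for $\Lambda_k,$ then some
$\lambda_k$-eigenfunctions form a harmonic map $u$ to a unit sphere. Thus
$N(u)\leqslant k$ and $\E(u)=\Lambda_k(\T^2,g).$
\end{Theorem}

\begin{Theorem}[Colbois, El Soufi, \cite{CES}; Petrides, \cite{Pet}; see
also~\cite{KNPP2}]\label{thEx}
Let $k\geqslant2.$ Then $\Lambda_k[c]\geqslant\Lambda_{k-1}[c]+8\pi.$ If this
inequality is strict, there is a harmonic map $u$ from $(\T^2,c)$ to a sphere
with $N(u)\leqslant k$ and $\E(u)=\Lambda_k[c].$ If
$\Lambda_k^*>\Lambda_{k-1}^*+8\pi,$ then $\Lambda_k^*$ is attained by a metric
induced by a possibly branched minimal immersion into a sphere.
\end{Theorem}

In the last assertion we have simplified the hypothesis of~\cite{Pet} using
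the value $8\pi k$ of the supremum on the sphere. We also need this value in
the following form.

\begin{Theorem}[Karpukhin, Nadirashvili, Penskoi, Polterovich,
\cite{KNPP1,KNPP2}]\label{thS}
If $U\in L^\infty(\mathbb S^2)$ is real and $\Delta-U$ has at most $k$
negative eigenvalues, then $\int_{\mathbb S^2}U\leqslant8\pi k.$
\end{Theorem}

\subsection{Estimating $N(2)$ via the Fermi curve}

On the sphere and the projective plane the suprema were found by bounding
$N(u)$ from below in terms of $\E(u)$ \cite{KNPP1,KarI}. We follow the same
plan. The new difficulty is that the conformal class can degenerate. Long
minimal tori may look like closed chains of spheres, and then $\E(u)$ does
exceed $8\pi N(u),$ see Section~\ref{otsuki}. We show that, for large energy,
this is possible only if the torus is very long compared with its energy.

\begin{Theorem}\label{index}
Consider a sequence of harmonic maps $u$ from tori of reduced moduli $a+ib$
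to unit spheres of arbitrary dimensions. If $\E(u)\to\infty$ and
$\inf\E(u)/b>0,$ then
$$
\liminf\frac{8\pi N(u)}{\E(u)}>1.
$$
\end{Theorem}

When $\E(u)/b$ is small, the torus can be cut at a small cost and compared
with the sphere, as in~\cite{Kang}.

To prove Theorem~\ref{index} we let the quasimomentum $q$ of the periodic
operator $\Delta-V$ vary. For each non-zero $q$ we construct a space on which
this operator is non-positive. The mean dimension of these spaces along a
line has an exact formula, which gives the borderline constant $8\pi.$ The
dimension jumps only along the real points of a complex curve, the Fermi
curve. If too many jumps occurred near $q=0,$ a limit of these curves would
contain infinitely many parallel complex lines, and an area bound excludes
this.

The family of flat connections used below is classical~\cite{Hit,Uhl}. Fermi
curves of harmonic tori in spheres were studied by Krichever and
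Nekrasov~\cite{KN}. Identity~\eqref{step} is analogous to the energy identity
of Guillemin and Kazhdan~\cite{GK}.

\section{Counting negative eigenvalues using the Fermi curve}

Write $\T^2=\C/\Lat$ and
$\Lat^*=\{\gamma\mid\re(\bar\gamma\Lat)\subset2\pi\Z\}.$ After a similarity,
$$
\Lat^*=\Z+\Z(a+ib),\qquad |a|\leqslant\tfrac12,\quad a^2+b^2\geqslant1,\quad b>0.
$$
Then $\T^2$ has area $4\pi^2/b,$ and the dual torus $\T^*=\C/\Lat^*$ has area
$b.$ Fix a non-constant harmonic map $u:\T^2\to\mathbb S^n.$ Let $\overline V$
be the mean of $V$ and put
$$
N=N(u),\qquad W=\frac{\E(u)}{4\pi}=\frac{\pi\overline V}{b}.
$$
The $L^2$ product on $\T^2$ is normalized by $\|1\|=1.$ In this section $C$
denotes absolute constants, while $O(\cdot)$ may depend on $u.$ For $q\in\C$
consider the self-adjoint operator
$$
L_q=(-2i\partial_z+\bar q)(-2i\partial_{\bar z}+q)-V,\qquad L_0=\Delta-V.
$$

\subsection{Non-positive subspaces}

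Split the trivial bundle $\C^{n+1}$ as $\C u\oplus u^\perp$ and identify a
function $f$ with the section $fu.$ The trivial connection is
$d=\nabla+\alpha,$ where $\nabla$ preserves the two summands and
$\alpha=du\,u^T-u\,du^T$ interchanges them. Put
$$
D=D_q=-2i\nabla_{\bar z}+q,\qquad B=-2i\alpha_{\bar z}.
$$
The adjoints are $D^*=-2i\nabla_z+\bar q$ and $B^*=-2i\alpha_z.$ The harmonic
map equation $\nabla_{\bar z}u_z=0$ and the diagonal part of
$[\partial_z,\partial_{\bar z}]=0$ give
\begin{equation}\label{rel}
DB^*=B^*D,\qquad D^*B=BD^*,\qquad D^*D+B^*B=DD^*+BB^*.
\end{equation}
On functions we have $D=-2i\partial_{\bar z}+q$ and $B^*B=BB^*=V.$ Hence the
form
$$
Q(\xi)=\|D\xi\|^2-\|B^*\xi\|^2=\|D^*\xi\|^2-\|B\xi\|^2
$$
equals $\langle L_qf,f\rangle$ on functions.

Let $q\notin\Lat^*.$ A \emph{chain} is a sequence of smooth sections
$\xi_0,\xi_1,\dots$ with
$$
D\xi_j+B\xi_{j+1}=0,\qquad j\geqslant0.
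$$
Let $\mathcal W_q^r$ be the space of first terms of the chains with
$\limsup\|\xi_j\|^{1/j}<r.$

This is a spectral subspace. Indeed, $D+B=-2i\partial_{\bar z}+q$ is
invertible, $K=(D+B)^{-1}B$ is compact, and
$D+\zeta B=(D+B)(1-(1-\zeta)K).$ So $D+\zeta B$ is invertible outside a
discrete set of \emph{singular} $\zeta\in\C.$ If none of them lies on the
circle $|\zeta|=r,$ then
\begin{equation}\label{proj}
\Pi_q^r=\frac1{2\pi i}\oint_{|\zeta|=r}(D+\zeta B)^{-1}B\,d\zeta
\end{equation}
is the finite rank Riesz projector of $K$ for the eigenvalues
$(1-\zeta)^{-1},$ $|\zeta|<r.$ On its range the operator $M=1-K^{-1}$ has
spectral radius less than $r$ and satisfies $D+BM=0,$ so $M^j\xi_0$ is a
chain. Conversely, a chain of growth rate less than $r$ satisfies
$(D+\zeta B)\sum_j\zeta^{-j-1}\xi_j=B\xi_0$ on $|\zeta|=r.$ It is therefore
determined by $\xi_0,$ and $\Pi_q^r\xi_0=\xi_0.$ Thus $\mathcal W_q^r$ is the
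range of $\Pi_q^r,$ and $\xi_j=M^j\xi_0.$

The reflection in $\C u$ commutes with $D$ and anticommutes with $B.$ Hence it
commutes with $\Pi_q^r$ and anticommutes with $M.$ Let $\Neg_q^r$ be the space
of functions in $\mathcal W_q^r.$ It is invariant under $M^2.$ Put
$$
\Neg_q=\Neg_q^1,\qquad \nu(q)=\dim\Neg_q,\qquad A_q=-D_q^{-1}L_q.
$$
Multiplication by the characters $e_\gamma=e^{i\re(\bar\gamma z)},$
$\gamma\in\Lat^*,$ identifies these objects at $q+\gamma$ and at $q.$

\begin{Proposition}\label{chains}
The operator $A_q$ preserves every $\Neg_q^r$ and commutes there with $M^2.$
It is nilpotent on each generalized eigenspace of $M^2$ with eigenvalue of
modulus $1.$ Moreover,
\begin{equation}\label{neg}
\|L_qf\|^2\leqslant-\|B\|^2\langle L_qf,f\rangle,\qquad f\in\Neg_q.
\end{equation}
\end{Proposition}

\begin{proof}
Let $\xi_j$ be the chain of $f\in\Neg_q^r.$ Put $\eta_0=-A_qf$ and
$\eta_j=D^*\xi_j+B^*\xi_{j-1}$ for $j\geqslant1.$ By~\eqref{rel}, for
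$j\geqslant1,$
$$
D\eta_j+B\eta_{j+1}=D^*(D\xi_j+B\xi_{j+1})+B^*(D\xi_{j-1}+B\xi_j)=0.
$$
Also $D\eta_0+B\eta_1=L_qf+Vf+D^*B\xi_1=D^*(Df+B\xi_1)=0.$ So $\eta_j$ is a
chain. Its growth rate is less than $r,$ since all $\xi_j$ lie in a
finite-dimensional space. Hence $A_qf\in\Neg_q^r.$ The equality
$D\eta_2=DD^*\xi_2-B^*B\xi_2=L_q\xi_2$ says that $M^2A_qf=A_qM^2f.$

Next,
$\langle D^*\xi_{j+1},B^*\xi_j\rangle=\langle B\xi_{j+1},D\xi_j\rangle
=-\|B\xi_{j+1}\|^2=-\|D\xi_j\|^2.$ Therefore
\begin{equation}\label{step}
Q(\xi_{j+1})-Q(\xi_j)=\|\eta_{j+1}\|^2.
\end{equation}
If $f\in\Neg_q,$ then $Q(\xi_j)\to0,$ and so $Q(f)\leqslant-\|\eta_1\|^2.$
Together with $L_qf=-B\eta_1$ this gives~\eqref{neg}. If $f$ is a common
eigenvector of $A_q$ and $M^2$ with $M^2f=\mu f,$ $|\mu|=1,$ then
$Q(\xi_2)=Q(\xi_0).$ Hence $\eta_1=0$ and $A_qf=0,$ which proves the
nilpotency.
\end{proof}

By~\eqref{neg}, $\nu(q)$ is at most the number of non-positive eigenvalues of
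$L_q.$ In particular, $\nu$ is bounded.

\subsection{The mean dimension}

Put $m(y)=\int_0^1\nu(x+iy)\,dx.$

\begin{Proposition}\label{mean}
There is a probability measure $\sigma$ on $(0,\infty)$ such that, for almost
all $s,$
\begin{equation}\label{rows}
m(bs)=W\int_0^\infty\frac{\#\{l\in\Z\mid |s+l|<t\}}{2t}\,d\sigma(t).
\end{equation}
In particular, $\int_{\T^*}\nu=bW.$
\end{Proposition}

\begin{proof}
For $|\zeta|=1$ the unitary connection
$\nabla^\zeta=\nabla+\zeta^{-1}\alpha_zdz+\zeta\alpha_{\bar z}d\bar z$ is flat
by~\eqref{rel}, so it is a sum of flat line bundles. Thus
$Z_\zeta=D_0+\zeta B=-2i\nabla^\zeta_{\bar z}$ has an orthonormal eigenbasis.
Its spectrum consists of $n+1$ cosets of $\Lat^*,$ which move in a Lipschitz
way with $\zeta.$ Hence for almost all $q$ the unit circle contains no
singular $\zeta.$

Let $P_\zeta$ be the spectral measure of $Z_\zeta$ at the unit vector $u,$ and
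let $P$ be the average of $P_\zeta$ over the unit circle. This is a
probability measure on $\C.$ All its moments are finite because $u$ is smooth.
It is invariant under $w\mapsto-w$ because $u$ and $\nabla^\zeta$ are real.
Since $\nabla u=0,$ we have $Z_\zeta u=\zeta Bu$ and
$Z_\zeta^*u=\bar\zeta B^*u.$ So $\int|w|^2dP_\zeta=\overline V$ and
$\int w^2dP_\zeta=\zeta^2\langle Bu,B^*u\rangle.$ Averaging gives
\begin{equation}\label{moments}
\int w\,dP=\int w^2dP=0,\qquad\int(\im w)^2dP=\overline V/2.
\end{equation}

The number $\nu(q)$ is the trace of $\Pi_q^1$ on functions. By~\eqref{proj},
the diagonal entry of $\Pi_q^1$ at $e_\gamma u$ is the average over $\zeta$ of
$\langle(Z_\zeta+q+\gamma)^{-1}Z_\zeta u,u\rangle.$ Using the symmetry of $P$
we obtain, for almost all $q,$
$$
\nu(q)=\sum_{\gamma\in\Lat^*}h(q+\gamma),\qquad h(q)=\int\frac{w}{w-q}\,dP(w).
$$
The function $h$ is locally integrable. By~\eqref{moments} it equals
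$q^{-2}\int w^3(w-q)^{-1}dP,$ so $h\in L^1(\C).$ As a distribution,
$\partial_{\bar q}h=-\pi qP.$

Let $H(y)=\re\int_{\mathbb R}h(x+iy)\,dx$ and let $P_2$ be the image of $P$
under $\im.$ Integrating the last equation in $x$ and taking imaginary parts,
we get $H'=-2\pi yP_2.$ Since $H$ is integrable and $P_2$ is even,
$$
H(y)=2\pi\int_{Y>|y|}Y\,dP_2(Y),\qquad m(y)=\sum_{l\in\Z}H(y+lb).
$$
This is~\eqref{rows}, with $\sigma$ the image of
$\frac{4\pi}{bW}Y^2dP_2(Y),$ $Y>0,$ under $t=Y/b.$ By~\eqref{moments} the mass
of $\sigma$ is $\pi\overline V/(bW)=1.$
\end{proof}

\subsection{The curve}

On $\C^2$ with coordinates $(q,p)$ put $\kappa=p-\bar q.$ The lattice $\Lat^*$
acts by $(q,p)\mapsto(q+\gamma,p+\bar\gamma).$ This action commutes with the
antiholomorphic involution $\iota(q,p)=(\bar p,\bar q),$ which preserves
$|\kappa|$ and has the plane $\{\kappa=0\}$ as its fixed set. We write
$$
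dd^c=2i\partial\bar\partial,\qquad
\omega_f=\tfrac i2\,df\wedge d\bar f,\qquad\omega=\omega_q+\omega_p.
$$
Thus $\omega$ is the area form on complex curves and $dd^c|\kappa|^2=4\omega.$

The \emph{Fermi curve} $\mathcal F$ is the set of $(q,p)$ for which
$(-2i\partial_z+p)(-2i\partial_{\bar z}+q)-V$ has a kernel. By Thomas's
theorem~\cite{Tho} on periodic Schr\"odinger operators, $L_q$ is invertible
for almost all $q.$ By analytic Fredholm theory, $\mathcal F$ is then a complex
analytic curve. Passing to adjoints shows that $\iota\mathcal F=\mathcal F.$

For $q\notin\Lat^*$ let $\kappa_j(q)$ be the non-zero eigenvalues of $A_q$ on
$\Neg_q,$ repeated with algebraic multiplicity. For almost all $q$ there are
$\nu(q)$ of them. Let $X\subset\mathcal F$ consist of the points
$(q,\bar q+\kappa_j(q)),$ with these multiplicities.

\begin{Proposition}\label{curve}
1) $X$ is an effective divisor in $\{q\notin\Lat^*,\ \kappa\ne0\},$ and
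$X+\iota X$ extends to an effective $\Lat^*$-invariant divisor $\Gamma$ in
$\C^2.$

2) As $q\to0,$
\begin{align}
\sum_j\log^+|\kappa_j(q)|&\leqslant\log\frac1{|q|}+O(1),\label{pole}\\
\sum_j\log^+\frac{|\kappa_j(q)|^2}{|q|}&\leqslant(N+3)\log\frac1{|q|}+O(1).
\label{fibre}
\end{align}

3) We have $\int_{X/\Lat^*}\omega_q=bW$ and, for all $S>0,$
\begin{equation}\label{area}
\Area\bigl((X\cap\{|\kappa|\leqslant S\})/\Lat^*\bigr)\leqslant16bW+8\pi S^2.
\end{equation}
\end{Proposition}

\begin{proof}
1) Fix $q_0\notin\Lat^*.$ Choose $r<1<R$ so that, for $q=q_0,$ all singular
$\zeta$ with $r\leqslant|\zeta|\leqslant R$ lie on the unit circle. Near $q_0$
the spaces $\Neg_q^r$ and $\Neg_q^R$ form holomorphic bundles
by~\eqref{proj}, and $A_q+\bar q=2i\partial_z+D_q^{-1}V$ acts on them
holomorphically. By Proposition~\ref{chains}, the eigenvalues of $A_q$ on
$\Neg_q^R/\Neg_q^r$ tend to $0$ as $q\to q_0.$ Now
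$\Neg_q^r\subset\Neg_q\subset\Neg_q^R.$ Hence near a point $(q_0,p_0)$ with
$\kappa\ne0,$ $X$ is the divisor of the holomorphic function
$\det\bigl((p-\bar q-A_q)|_{\Neg_q^r}\bigr).$

On the regular part of $\mathcal F,$ the multiplicity of $X$ is therefore
locally constant away from $\{\kappa=0\}$ and from isolated points over
$\Lat^*.$ (It is zero on any component where $q$ is constant.) Near a regular
point with $\kappa=0,$ the involution $\iota$ is the reflection of a disc in
an arc. So $X+\iota X$ has the same multiplicity on both sides of the arc.
Hence its multiplicity is constant on each irreducible component of
$\mathcal F.$

2) For small $q,$ all eigenvalues of $L_q$ except the lowest $N$ are at least
$-O(|q|).$ By~\eqref{neg}, $\|L_qf\|=O(1)\|f\|$ on $\Neg_q,$ and
$\|L_qf\|=O(|q|^{1/2})\|f\|$ on a subspace of $\Neg_q$ of codimension at most
$N.$ The operator $D_q^{-1}$ is $q^{-1}$ on constants and is uniformly bounded
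on functions of mean zero. Thus the singular values
$s_1\geqslant s_2\geqslant\dots$ of $A_q|_{\Neg_q}$ satisfy
$$
s_1=O(|q|^{-1}),\qquad s_2=O(1),\qquad s_{N+2}=O(|q|^{1/2}),
$$
and their number is bounded. Weyl's inequalities between eigenvalues and
singular values give $\sum\log^+(|\kappa_j|/t)\leqslant\sum\log^+(s_j/t).$ Take
$t=1$ and $t=|q|^{1/2}.$

3) The first formula follows from Proposition~\ref{mean}. For the second we
use the following form of Stokes' theorem. Let $F$ be a continuous function on
$(\T^*\setminus0)\times\C_\kappa$ which vanishes near $\{\kappa=0\}$ and is
locally a difference of plurisubharmonic functions. Let $F_*(q)$ be its sum
over the points of $X$ above $q.$ If $dd^cF$ has finite negative part on
$X/\Lat^*,$ then
\begin{equation}\label{stokes}
F_*(q)\leqslant\beta\log\frac1{|q|}+O(1)\ \text{ as }q\to0
\quad\Longrightarrow\quad\int_{X/\Lat^*}dd^cF\leqslant2\pi\beta.
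\end{equation}
Indeed, the $\kappa_j$ are locally bounded on $\T^*\setminus0$
by~\eqref{neg}. So the projection is proper on the part of $X/\Lat^*$ in the
support of $F,$ and it maps the measure $dd^cF$ to $dd^cF_*.$ If $v(t)$ is the
mean of $F_*$ over the circle $|q|=e^{-t},$ then $2\pi v'(t)$ is the mass of
$dd^cF_*$ outside this circle. It converges to the integral
in~\eqref{stokes}, while $v(t)\leqslant\beta t+O(1).$

Let $G=\log(1+|\kappa|^2/S^2).$ In a local parameter on $X,$ the gradient of
$|\kappa|^2$ has length at most $2|\kappa|(|p'|+|q'|).$ So the density of
$dd^cG$ is at least
$$
\frac{4S^2(|p'|^2+|q'|^2)-8|\kappa|^2|p'||q'|}{(S^2+|\kappa|^2)^2}
\geqslant\frac{2S^2(|p'|^2+|q'|^2)}{(S^2+|\kappa|^2)^2}-\frac{8|q'|^2}{S^2}.
$$
Apply~\eqref{stokes} to $F=\max(G-\epsilon,0).$ Here
$dd^cF\geqslant\mathbf 1_{\{G>\epsilon\}}dd^cG,$ and $\beta=2$
by~\eqref{pole}. Letting $\epsilon\to0$ we obtain
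$$
\int_{X/\Lat^*}\frac{2S^2\omega}{(S^2+|\kappa|^2)^2}
\leqslant\frac{8bW}{S^2}+4\pi,
$$
which implies~\eqref{area}.
\end{proof}

\subsection{Comparison of $N$ with the mean dimension}

Let $\mathbb B_r$ be the ball of radius $r$ about the origin of $\C^2$ and put
$$
\Theta(r)=r^{-2}\Area(\Gamma\cap\mathbb B_r).
$$
By Lelong's monotonicity theorem, $\Theta$ is non-decreasing.

\begin{Proposition}\label{compare}
For $r\geqslant1$ and almost all $|y|<r,$
$$
m(y)\leqslant N+3+C\Theta(5r).
$$
\end{Proposition}

\begin{proof}
We first compare $N$ with an average of $\nu$ near $0.$ Fix a smooth function
$\psi(p),$ positive for $p\ne0,$ such that $\psi\leqslant\min(|p|^2,\frac14),$
$\psi=|p|^2$ near $0$ and $\psi=\frac14$ for $|p|\geqslant1.$ Fix a smooth
convex function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on
$[1,\infty).$ Put
$$
F=\chi\bigl(\log\psi(p)-\log|q|\bigr).
$$
This function is supported over the disc $|q|\leqslant\frac14,$ which embeds
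in $\T^*.$ It vanishes near the points with $\kappa=0,$ $q\ne0,$ because
$\psi(p)\leqslant|q|/2$ there. Since $|p|^2\leqslant2|\kappa|^2+2|q|^2,$
estimate~\eqref{fibre} allows us to take $\beta=N+3$ in~\eqref{stokes}.

For $|p|\geqslant1$ we have $dd^cF=2\pi\varphi(q)\omega_q,$ where $\varphi$ is
a fixed smooth probability density on $|q|\leqslant\frac14.$ For
$|p|\leqslant1$ we have $dd^cF\geqslant\chi'dd^c\log\psi\geqslant-C\omega.$ So
$dd^cF\geqslant2\pi\varphi\,\omega_q-C\mathbf 1_{\mathbb B_2}\omega$
everywhere, and~\eqref{stokes} gives
\begin{equation}\label{disc}
\int\nu\varphi\leqslant N+3+C\Theta(2).
\end{equation}

We now bound the total variation of $\nu$ on the band
$\Omega=\{q\in\C/\Z\mid|\im q|<r\}.$ Let $\phi\geqslant0$ be a fixed cutoff
function of $(\im q/r,\kappa/r),$ equal to $1$ where
$|\im q|,|\kappa|\leqslant r$ and supported where
$|\im q|,|\kappa|\leqslant2r.$ Then $|dd^c\phi|\leqslant Cr^{-2}\omega.$ The
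ball $\mathbb B_{5r}$ contains at least $r$ periods of the support of $\phi.$
Hence the part of $\Gamma/\Z$ in this support has area at most
$25r\Theta(5r).$

For $0<s<1$ the function $\rho_s=\sqrt{s^2+|\kappa|^2}$ is convex, and
$dd^c\rho_s\geqslant\omega/(2s)$ where $|\kappa|\leqslant s.$ Since $\Gamma$
has no boundary,
$$
\frac1{2s}\Area\bigl((\Gamma/\Z)\cap\{q\in\Omega,\ |\kappa|\leqslant s\}\bigr)
\leqslant\int_{\Gamma/\Z}\phi\,dd^c\rho_s
=\int_{\Gamma/\Z}\rho_s\,dd^c\phi\leqslant C\Theta(5r).
$$
Let $\nu_s(q)=\sum_j\chi_1(|\kappa_j(q)|/s),$ where $\chi_1$ is smooth,
vanishes near $0$ and equals $1$ on $[1,\infty).$ The function $\nu_s$ is
bounded. Away from $\Lat^*$ it is continuous, and it is smooth outside a
discrete set. Its gradient comes only from the part of $X$ with
$|\kappa|\leqslant s,$ and $(1+|dp/dq|)\,\omega_q\leqslant2\omega$ on $X.$ So
the last estimate gives $\int_\Omega|d\nu_s|\leqslant C\Theta(5r).$ As $s\to0,$
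$\nu_s\to\nu$ boundedly almost everywhere. Therefore the total variation of
$\nu$ on $\Omega$ is at most $C\Theta(5r).$

The variation in $y$ bounds the essential oscillation of $m$ on $(-r,r),$ and
the variation in $x$ bounds $\int_\Omega|\nu(q)-m(\im q)|.$ Hence
$|m(y)-\int\nu\varphi|\leqslant C\Theta(5r)$ for almost all $|y|<r.$ It remains
to add~\eqref{disc}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Proof of Theorem~\ref{index}}

We omit the index of the sequence. By assumption $W\to\infty$ and $b/W$ is
bounded. Pass to a subsequence along which $N/W$ tends to its lower limit,
which we may assume finite. We must show that this limit is greater than
$\frac12.$

\begin{Proposition}\label{density}
Along a further subsequence, the quantity
$$
\vartheta(\delta)=\limsup\frac{\Theta(5\max(1,\delta b))}{W}
$$
tends to $0$ as $\delta\to0.$
\end{Proposition}

\begin{proof}
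Consider the closed positive currents $T=W^{-1}[b^{-1}\Gamma]$ on $\C^2.$ They
are invariant under $b^{-1}\Lat^*.$ Let $\Sigma=\{|\re q|<1,\ |\im q|<1\}.$
This set is covered by $Cb$ fundamental domains. By~\eqref{area}, the mass of
$T$ in $\Sigma\cap\{|\kappa|\leqslant S\}$ is at most
\begin{equation}\label{mass}
Cb\cdot\frac{bW+b^2S^2}{b^2W}=C\Bigl(1+\frac{S^2b}{W}\Bigr),
\end{equation}
and the same holds over any translate of the square. So a subsequence
converges weakly to a closed positive current $T_\infty.$ The mass of $T$ in
$\mathbb B_\rho$ is $\rho^2\Theta(\rho b)/W.$ We may assume that either $a+ib$
converges or $b\to\infty.$

Suppose that $a+ib$ converges. Then $T_\infty$ is invariant under the limit
lattice. Since $b/W\to0,$ its total mass on the quotient is finite
by~\eqref{mass}. Test it on the quotient against
$dd^c(|\kappa|^2\phi(\kappa/S)),$ where $\phi$ is a cutoff equal to $1$ on the
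unit disc. We find that the mass in $\{|\kappa|<S\}$ is at most $C$ times the
mass in $\{|\kappa|\geqslant S\}.$ Letting $S\to\infty$ gives $T_\infty=0.$
Hence $\vartheta\equiv0.$

Suppose that $b\to\infty.$ Then $\vartheta(\delta)$ is at most
$(5\delta)^{-2}$ times the mass of $T_\infty$ in
$\overline{\mathbb B}_{5\delta}.$ So it suffices to prove that the Lelong
number $c$ of $T_\infty$ at the origin is zero. Assume $c>0.$

The current $T_\infty$ is invariant under the translations by $(t+il,t-il),$
$t\in\mathbb R,$ $l\in\Z,$ so it has Lelong number $c$ at all these points.
Siu's theorem (\cite{Siu}, see also~\cite[Chapter~III, \S8]{Dem}) states that
the set where the Lelong number is at least $c$ is analytic, and that the part
of the current carried by an irreducible curve is the integration current of
that curve times the generic Lelong number along it. It follows that the part
of $T_\infty$ carried by each complex line $\ell_l=\{q-p=2il\}$ is
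$c_l[\ell_l]$ with $c_l\geqslant c.$

On any complex curve
$$
\omega-2\omega_{q-p}\leqslant3\omega_q,\qquad
\omega-2\omega_{q-p}\leqslant3\omega_p.
$$
We use the first inequality on $X$ and the second on $\iota X.$ By
Proposition~\ref{curve},
$\int_{X/\Lat^*}\omega_q=\int_{\iota X/\Lat^*}\omega_p=bW.$ Counting
fundamental domains as above and passing to the limit, we get
$$
\int\phi\,T_\infty\wedge(\omega-2\omega_{q-p})\leqslant C
$$
for every continuous $0\leqslant\phi\leqslant1$ with compact support in
$\Sigma.$ Let $\phi$ decrease to the indicator function of
$(\ell_1\cup\dots\cup\ell_L)\cap\{|q|\leqslant\frac12\}.$ The form
$\omega_{q-p}$ vanishes on these lines, and each piece has area $\pi/2.$ Thus
$cL\pi/2\leqslant C$ for all $L,$ a contradiction.
\end{proof}

For $0<\delta\leqslant\frac14$ let $J_\delta(t)$ be the mean over $|s|<\delta$
of the integrand in~\eqref{rows}. Propositions~\ref{mean} and~\ref{compare}
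give
\begin{equation}\label{lower}
\frac NW\geqslant\int J_\delta\,d\sigma-C\vartheta(\delta)-o(1).
\end{equation}
We need three elementary bounds.
\begin{itemize}
\item If $t\leqslant1,$ the term $l=0$ gives
$J_\delta(t)\geqslant\min(2,\frac1{2t}).$
\item If $1-\frac\delta2\leqslant t\leqslant1,$ a second integer is counted
when $|s|>\frac\delta2,$ so $J_\delta(t)\geqslant\frac34.$
\item If $t\geqslant1,$ at least $\lfloor2t\rfloor$ integers are counted for
almost all $s,$ so $J_\delta(t)\geqslant\frac23.$
\end{itemize}
Let $0<\delta'<\delta.$ For $t\leqslant1-\frac\delta2$ both $J_{\delta'}(t)$
and $J_\delta(t)$ are at least $\frac12+\frac\delta4.$ For larger $t$ they are
at least $\frac12$ and $\frac23$ respectively. Hence
$$
(1-\delta)J_{\delta'}(t)+\delta J_\delta(t)\geqslant\frac12+\frac\delta6
\qquad\text{for all }t>0.
$$
The same combination of inequalities~\eqref{lower} yields
$$
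\lim\frac NW\geqslant\frac12+\frac\delta6-C\delta\vartheta(\delta)
-C\vartheta(\delta').
$$
By Proposition~\ref{density} we can fix $\delta$ with
$C\vartheta(\delta)\leqslant\frac1{12}$ and then let $\delta'\to0.$ The limit
is at least $\frac12+\frac\delta{12},$ and Theorem~\ref{index} is proved.
$\Box$

\subsection{Long tori}

The next estimate is a weak form of Kang's
inequality~\cite[Theorem~1.2]{Kang}. For completeness we give his argument,
with a cruder choice of the cut.

\begin{Proposition}\label{cut}
Every non-constant harmonic map from a torus to a unit sphere satisfies
$\E(u)\leqslant8\pi N(u)+6\sqrt{\E(u)/b}.$
\end{Proposition}

\begin{proof}
Since $N(u)\geqslant1,$ we may assume $\E=\E(u)\geqslant8\pi.$ Rescale the
torus so that it is glued from a cylinder of circumference $1$ and height $b,$
with height coordinate $t.$ Put $h=\sqrt{b/\E}<b.$ By averaging we can choose
the origin of $t$ so that the integral of $V$ over $|t|\leqslant h/2$ is at
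most $\E h/b.$ Let $\eta=|\sin(\pi t/h)|$ on this band and $\eta=1$ elsewhere.

Cut the torus along $t=0$ and embed the resulting cylinder conformally in
$\mathbb S^2.$ For $v\in C^\infty(\mathbb S^2),$ integration by parts on the
cylinder gives
$$
\int\bigl(|d(\eta v)|^2-V\eta^2v^2\bigr)
\leqslant\int_{\mathbb S^2}|dv|^2-\int(V\eta^2+\eta\eta'')v^2.
$$
Since $\eta v\in H^1(\T^2),$ the form on the right has index at most $N(u).$
By Theorem~\ref{thS},
$$
8\pi N(u)\geqslant\int(V\eta^2+\eta\eta'')
\geqslant\E-\frac{\E h}{b}-\frac{\pi^2}{2h}\geqslant\E-6\sqrt{\E/b}.\qedhere
$$
\end{proof}

\subsection{End of the proof}

Let $\varepsilon_k$ be the supremum of $\max(\E(u)-8\pi k,0)$ over all
harmonic maps from tori to unit spheres with $N(u)\leqslant k.$ It is finite
by Proposition~\ref{cut}, as $b\geqslant\sqrt3/2.$

Suppose that $\varepsilon_k\not\to0.$ Then there are $\epsilon>0$ and a
sequence of maps with $N(u)\leqslant k,$ $\E(u)\geqslant8\pi k+\epsilon$ and
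$k\to\infty.$ Proposition~\ref{cut} gives $\E(u)/b\geqslant\epsilon^2/36.$
Since $\E(u)\to\infty$ and $8\pi N(u)\leqslant\E(u),$ this contradicts
Theorem~\ref{index}. So $\varepsilon_k\to0,$ and statement 1) follows from
Theorem~\ref{thESI}.

By Theorem~\ref{thEx} the sequence $\Lambda_k^*-8\pi k$ is non-decreasing. Its
first term is $c_1=8\pi^2/\sqrt3-8\pi>0.$ Choose $k_0\geqslant1$ such that
$\varepsilon_k<c_1$ for $k>k_0.$ For such $k$ every extremal value of
$\Lambda_k$ is less than $\Lambda_k^*.$ Maximal metrics are extremal, so
statement 3) follows. By the definition of $\varepsilon_k,$ this also excludes
maximal metrics with conical singularities induced by harmonic maps.

For $k>k_0$ and any conformal class $c,$ Theorem~\ref{thEx} gives
$$
\Lambda_k[c]\leqslant\max\bigl(\Lambda_{k-1}[c]+8\pi,\ 8\pi k+\varepsilon_k\bigr)
\leqslant\Lambda_{k-1}^*+8\pi.
$$
Hence $\Lambda_k^*-8\pi k$ is constant for $k\geqslant k_0.$ Let $k_*$ be the
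first index at which it takes its final value. If $k_*=1,$ let $g_*$ be the
equilateral metric. Otherwise $\Lambda_{k_*}^*>\Lambda_{k_*-1}^*+8\pi,$ and
$g_*$ is provided by Theorem~\ref{thEx}. This proves statement 4).
Statement 2) is proved in the next section. $\Box$

\section{The Otsuki tori $O_{\frac{m}{2m-1}}$}\label{otsuki}

Let $m,l$ be coprime positive integers with
$\frac12<\frac ml<\frac{\sqrt2}2.$ The Otsuki torus $O_{\frac ml}$ is the
minimal torus in $\mathbb S^3$ formed by the points
$(e^{i\theta}\cos\phi,\,e^{i\alpha}\sin\phi),$ where $\alpha$ is arbitrary and
$(\phi,\theta)$ runs along a closed geodesic of the metric
$$
4\pi^2\sin^2\phi\,(d\phi^2+\cos^2\phi\,d\theta^2).
$$
Along this geodesic $\phi$ makes $l$ full oscillations while $\theta$
increases by $2\pi m.$ The area of the torus is the length of the geodesic.
Penskoi~\cite{PenO} proved that $N(2)=2m-1,$ so the induced metric is extremal
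for $\Lambda_{2m-1}.$

The area is computed as in~\cite{KarN}. By Clairaut's relation, $\sin^2\phi$
oscillates between $\frac12-c$ and $\frac12+c$ for some $0<c<\frac12.$ The
substitution $\sin^2\phi=\frac12+c\cos s$ gives
$$
\Area(O_{\frac ml})=2\pi l\int_0^\pi\sqrt{\tfrac12+c\cos s}\,ds.
$$
The integral is an even, strictly concave function of $c,$ equal to $2$ at
$c=\frac12.$ Hence the area is greater than $4\pi l.$ Taking $l=k=2m-1$ with
$m\geqslant2,$ we obtain a metric extremal for $\Lambda_k$ with
$\Lambda_k>8\pi k.$ This proves statement 2) of Theorem~\ref{main}.

Thus for odd $k$ these tori have, up to an error tending to zero, the largest
area among all minimal tori with $N(2)=k$ in spheres of all dimensions. It
remains open whether some minimal torus with $N(2)\geqslant3$ exceeds the
value in~\eqref{conj}. By Theorem~\ref{main}, this can happen only for
finitely many values of $N(2).$

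\end{document}
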